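\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Turbulent Diffusion in Steady 3-dimensional Gaussian Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A particle is carried by a time independent incompressible random flow in $\R^3$ and is subject to molecular diffusion. We exhibit isotropic, mean zero Gaussian velocity fields, with continuously differentiable realizations and finite range of dependence, whose effective diffusivity stays bounded away from zero as the molecular diffusivity vanishes. The fields are sums of a smooth large scale flow and a weak small scale flow.
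\end{abstract}

\section{Introduction}\label{s1}

Let $X_t$ solve the equation
\begin{equation}\label{sde}
dX_t=v(X_t)\,dt+\sqrt\eps\,dW_t,\qquad X_t\in\R^3,
\end{equation}
where $W_t$ is a Brownian motion and $v$ is an independent incompressible random field which does not depend on time. Suppose that $v$ is the curl of a stationary, ergodic, isotropic Gaussian field with $C^2$ realizations. For each $\eps>0$ the process then homogenizes (\cite{Oe}, \cite{FK1}, \cite[Chapter 11]{KLO}). More exactly, there is a function $\psi$ with $\frac\eps2\Delta\psi+v\cdot\nabla\psi=0$, such that $\nabla\psi-e_1$ is an $L^2$ limit of gradients of stationary functions, and $n^{-1/2}X_{nt}$ converges to a Brownian motion with covariance $D(\eps)I$, where
\begin{equation}\label{D}
D(\eps)=\eps\,\E|\nabla\psi|^2\ge\eps .
\end{equation}
The number $D(\eps)$ is the effective diffusivity.

A basic question, which goes back to Taylor \cite{Ta}, is whether stirring produces diffusion by itself, that is, whether $D(\eps)$ stays away from zero as $\eps\to0$. This is called turbulent, or residual, diffusivity. For steady planar flows closed stream lines stand in the way. Koralov \cite{K} proved that the effective diffusivity of every nondegenerate periodic cellular flow is asymptotic to a multiple of $\sqrt\eps$, extending a result of Fannjiang and Papanicolaou \cite{FP}. For random planar flows the prediction is $\eps^{3/13}$ \cite{Is}. For steady isotropic Gaussian flows in three dimensions, the simulations of Kraichnan \cite{Kr} and the expansions of Phythian and Curtis \cite{PC} point to a positive limit, while the general bounds \cite{AM} give only $\eps\le D(\eps)\le \eps+C/\eps$.

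The rigorous results use other sources of randomness. Diffusion at $\eps=0$ is known for classes of fields which are mixing in time (\cite{CX}, \cite{FK2}, \cite{K2}). For a steady field with nonzero mean, Kesten and Papanicolaou \cite{KP} obtained a diffusion in the limit of weak fluctuations. Residual diffusivity was proved in \cite{IN} and \cite{CIN} for expanding Bernoulli maps. The anomalous diffusion of \cite{AV} and \cite{ABK} takes place in fields which are not Lipschitz. We know of no proof of residual diffusivity for a steady mean zero Gaussian field with Lipschitz realizations. Such a field has unique stream lines, which may come back to the places they have visited.

We treat the following fields. Let $\mathcal W_0$ and $\mathcal W$ be independent $\R^3$-valued white noises on $\R^3$. Let $q_0$ and $q$ be radial functions supported in the ball of radius $1/2$, where $q_0\not\equiv0$ is smooth and
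\begin{equation}\label{q}
c(1+|k|)^{-\alpha-5/2}\le\widehat q(k)\le C(1+|k|)^{-\alpha-5/2}.
\end{equation}
(For example, multiply a Bessel kernel by a smooth positive definite cutoff.) Put
\begin{equation}\label{v}
v(x)=U(x/L)+\delta u(x),\qquad U=\curl(q_0*\mathcal W_0),\quad u=\curl(q*\mathcal W).
\end{equation}
This field is Gaussian and isotropic, and has mean zero and finite range of dependence. Its energy spectrum decays like $|k|^{-2\alpha-1}$. For $\alpha>1$ its gradient is locally H\"older continuous.

\begin{theorem}\label{main}
Let $1<\alpha<3/2$. There is $\delta_0>0$ such that for each $\delta\in(0,\delta_0)$ and all sufficiently large $L$ the effective diffusivity of the field (\ref{v}) satisfies
\[
\inf_{\eps>0}D(\eps)>0 .
\]
\end{theorem}

\noindent{\bf Remark.} The field is fixed before $\eps$ tends to zero. By scaling, the conclusion also holds for $U(x)+\delta u(Lx)$. Thus each of the smooth flows $U$ acquires turbulent diffusivity after an isotropic perturbation of arbitrarily small energy. We prove neither a uniform upper bound on $D(\eps)$ nor the existence of a limit. The separation of scales is used only in Section \ref{s5}. The condition $\alpha<3/2$ is essential only in Lemma \ref{return}, and the question remains open for smoother fields.
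\medskip

The plan of the proof is as follows. At rare places the field contains a horseshoe of almost full dimension, which we call a mixer. Suppose that a particle is displaced at random by a distance $\rho$ at the entrance and at the exit of a mixer. Then a portion $\rho^{O(\beta)}$ of the flux forgets its past completely, and $\beta$ is as small as we like. The successive mixers at which this happens form a discrete time chain. It takes the place of the chain on the separatrices in \cite{K}. Heteroclinic orbits connect the mixers into a percolating network. With $\rho=\sqrt\eps$ this would already give $D(\eps)\ge\eps^{O(\beta)}$.

To remove the power of $\eps$ we let the fine Gaussian modes of the field make the displacements, in place of the molecular noise. This gives a chain for each scale of a rapidly decreasing sequence. The chain is Markov up to a very small error, because a path is unlikely to meet the same mode twice. We compare the Dirichlet forms of consecutive chains, and the errors are summable. The finest chain is controlled by $D(\eps)$, while the coarsest one is nondegenerate uniformly in $\eps$.

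Several ingredients are borrowed. The regeneration is a form of Nummelin's splitting \cite{Nu}. Thick horseshoes are familiar in conservative dynamics \cite{Du}. Small scales replace a diffusivity in \cite{AV} as well, by a different mechanism. Perturbing an orbit at a point which it does not revisit is a method of Kaloshin and Hunt \cite{KH}. Section \ref{s5} uses the limit of \cite{KP}, the growth of curves in stochastic flows in the spirit of \cite{CSS} and \cite{DKK}, and the construction of Lipschitz percolation in \cite{DD}.

The chains are constructed in Section \ref{s2}, and their approximate Markov property is established in Section \ref{s3}. In Section \ref{s4} we compare the scales and deduce Theorem \ref{main} from a percolation statement, which is proved in Section \ref{s5}. Four technical lemmas are postponed to Section \ref{s6}.

\section{Construction of the Discrete Time Chains}\label{s2}

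Fix $\sigma\in(\alpha+\frac12,2)$ and put
\[
\nu=(2-\sigma)/4,\qquad \gamma=10^{-6}\nu,\qquad\beta=\gamma/400 .
\]
The main parameters will be chosen in the order $N,\kappa,\mu,\delta,M,L,\varphi_1$. The constants $c$ and $C$ never depend on $\varphi_1$, on $\eps$, or on the level $k$ introduced below. All the statements are for sufficiently small $\varphi_1$.

We use two elementary facts about smooth divergence free fields. First, two disjoint transversal rectangles can be joined by a thin flow tube which realizes any given flux preserving diffeomorphism between them. To see this, embed the product of a rectangle and a segment so that the embedding follows the given flow near the two ends, and push forward the flux form. Second, a field which is given on finitely many boxes and thin tubes, and is constant outside a ball containing them, extends to $\R^3$. Indeed, take a smooth extension which is divergence free near this set. Its divergence has integral zero and is supported in the connected open complement, so it is the divergence of a field supported there.

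Take three disjoint copies of the cube $[-3,3]^3$, called the inlet, the core and the outlet, with the field $e_3$ in each. Let $\Sigma^-,\Sigma,\Sigma^+$ be their sections $\{x_3=0\}$. Let $N$ be large, depending on $\beta$. Put $\lambda=20N$, $c_i=i/2N$, and
\[
T_i(x_1,x_2)=\big(\lambda(x_1-c_i),\,c_i+x_2/\lambda\big),\qquad |x_1-c_i|\le3/\lambda,\quad |x_2|\le3,\quad 0\le i\le N .
\]
Add flow tubes which realize $T_0$ as a map from $\Sigma^-$ to $\Sigma$, the maps $T_1,\dots,T_N$ from $\Sigma$ to itself, and $T_0$ from $\Sigma$ to $\Sigma^+$. Let $\cN$ be the union of the cubes and the tubes, and let $v_*$ be the field on $\cN$.

Choose $\kappa$ small. For a field within $5\kappa$ of $v_*$ in $C^1(\cN)$ the Poincar\'e maps are $C^1$-close to the $T_i$. They preserve the cone $|dx_2|\le|dx_1|$ and expand $dx_1$ in it by a factor between $\lambda/2$ and $2\lambda$. Their inverses do the same with the coordinates interchanged. The points of $\Sigma^-$ whose orbits enter the core and then follow a given infinite word in the letters $1,\dots,N$ form a graph over $|x_2|\le2$, called a {\it stable leaf}. {\it Unstable leaves} in $\Sigma^+$ are defined by reversing time. If two words first differ in the $n$-th letter, the gap between their leaves is between $c(2\lambda)^{-n}$ and $C(\lambda/2)^{-n}$. Hence, for large $N$,
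\begin{equation}\label{thick}
\text{there are at least $c\rho^{-1+\beta/4}$ leaves of each kind at mutual distance $\ge\rho$.}
\end{equation}
This remains true, with another $c$, if finitely many initial letters are prescribed.

Next we single out some Gaussian modes. Let $\chi(x_3)\ge0$ be smooth and supported in $[-1,1]$, with integral one. Let $\zeta(x_1,x_2)$ be smooth, supported in $[-3,3]^2$, and equal to one on $[-2,2]^2$. Put
\[
w_1=\curl(x_2\zeta\chi e_3),\qquad w_2=-\curl(x_1\zeta\chi e_3),\qquad w_3=\curl(x_1\zeta\chi e_2).
\]
For $|x_1|,|x_2|\le2$ we have $w_1=\chi e_1$, $w_2=\chi e_2$, and $\int w_i\,dx_3=e_i$ for all $i$. By (\ref{q}), the Cameron--Martin norm of $\curl b$ for the field $u$ is at most $C\|b\|_{H^{\alpha+5/2}}$. Therefore, if $j$ runs through an $r$-separated set,
\begin{equation}\label{CM}
\Big\|\sum_{j,i}\xi_{ji}\,r^sw_i\Big(\frac{\cdot-j}{r}\Big)\Big\|_{CM}\le Cr^{s-\alpha}\Big(\sum\xi_{ji}^2\Big)^{1/2}.
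\end{equation}
(For integer Sobolev orders use scaling and bounded overlap, and then interpolate.) If $s>\alpha$ and $r$ is small, the covariance of this sum, with independent standard Gaussian $\xi_{ji}$, is dominated by that of $v$. The sum can then be split off from $v$ as an independent summand.

Let $1/\varphi_1$ be a large integer, and put
\[
\varphi_{k+1}=\varphi_k^{100},\qquad r_k=\varphi_k^{1/\gamma},\qquad\rho_k=r_k^{100}.
\]
The points of a lattice $M_0\Z^3$, for which the sets $a+\cN$ are disjoint, are called sites. A site is even or odd according to the parity of $a_1/M_0$. At each site with the parity of $k$ we place the {\it modes of level $k$}. These are the fields $r_k^{99}w_i((x-j)/r_k)$, where $j$ runs through the square grid of mesh $r_k$ in $[-\frac52,\frac52]^2$, on the plane $x_3=-1$ of the inlet and on the plane $x_3=1$ of the outlet. By (\ref{CM}), summed over $k$, we may write $v$ as the sum of all these modes, with independent standard Gaussian coefficients, and an independent field $v^0$.

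A coefficient of level $k$ is {\it moderate} if its absolute value is at most $1/r_k$. A site $a$ is a {\it mixer} if $\|v^0(a+\cdot)-v_*\|_{C^1(\cN)}<2\kappa$ and all the coefficients at $a$ are moderate. Modes with moderate coefficients have total $C^1$ norm $O(r_1^{97})$. Given that $a$ is a mixer, its coefficients are still independent.

By (\ref{D}) we may assume that $\sqrt\eps<\rho_1$. Let $K\ge2$ be the first index with $\rho_K\le\sqrt\eps$. Fix a level $k\le K$ and a mixer $a$ of that parity, and put $\rho=\max(\rho_k,\sqrt\eps)$.
\begin{itemize}
\item If $k<K$, let $v'$ be $v$ with the modes of level $k$ at $a$ removed. Let $\cF_a$ be generated by $v^0$, by all the other coefficients, and by the event that $a$ is a mixer.
\item If $k=K$, let $v'=v$, and let $\cF_a$ be generated by $v^0$ and all the coefficients.
\end{itemize}
Consider the points of the inlet with $-\frac52\le x_3\le-2$ which $v'$ carries, within the inlet, to a stable leaf. Let $A=A_a$ be the $\rho$-neighborhood of this set. Define $B=B_a$ in the same way, using the outlet, the range $2\le x_3\le\frac52$, and the unstable leaves. By (\ref{thick}), $\rho^\beta\le|A|,|B|\le C$. A mode of level $k$ is {\it near} a point of $A$ or $B$ if its center is within $10r_k$ of the stream line of $v'$ through this point in the same cube.

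Let $Y_n$ be the positions of the process at the times of an independent Poisson clock with a small rate $\mu$. The part of the path between two consecutive times is a {\it step}. A step from $x\in A$ to $y\in B$ is {\it regular} if it stays in $a+\cN$ and, when $k<K$, meets the supports of only those modes of level $k$ which are near $x$ or $y$. We write $P_x$ for the law of the process in a fixed field. The next lemma is proved in Section \ref{s6}.

\begin{lemma}\label{doeblin}
For every $x\in A$ we have, as measures on $B$,
\[
\E\big[P_x(\text{the first step is regular},\ Y_1\in dy)\,\big|\,\cF_a\big]\ge\rho^\beta\,dy .
\]
\end{lemma}

Lebesgue measure is invariant for (\ref{sde}). Thus the two-sided path, with $Y_0=X_0$ distributed by Lebesgue measure, has a $\sigma$-finite law which is invariant under the shift by one step. Its past is a diffusion with drift $-v$. The measure of an event under this law will be called its {\it rate}.

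Since $\varphi_k\le\rho^{3\beta}$, Lemma \ref{doeblin} allows us to mark the regular steps, independently and with an $\cF_a$-measurable probability depending on their endpoints, so that the rate $Q_a$ of marked steps satisfies
\begin{equation}\label{prod}
\E[Q_a(dx,dy)\,|\,\cF_a]=\varphi_k\,\frac{dx}{|A|}\,\frac{dy}{|B|}\qquad\text{on }A\times B .
\end{equation}
The density on the right is at most one. A marked step is a {\it capture of level $k$} at $a$. For $k=K$ there is no averaging in (\ref{prod}), so the process regenerates exactly at a capture.

Let $w_k(a,b)$ be the rate of captures of level $k$ at $a$ for which the next capture of this level is at $b$. Define $w_{k,k+1}(a,b)$ in the same way, counting the captures of both levels $k$ and $k+1$. These two levels use mixers of opposite parities.

All our objects will be stationary under a lattice $M\Z^3\subset2M_0\Z^3$. We write $\langle F(a)\rangle$ for the expected sum of $F(a)$ over the mixers in one period cell. Modulo the periods, the field and the path form a system with a finite invariant measure, so Poincar\'e's recurrence theorem and Kac's formula apply. In particular, each of our matrices $w$ satisfies $\sum_bw(a,b)=\sum_bw(b,a)=:w(a)$, and $\langle w_k(a)\rangle\le C\varphi_k$. For a function $f$ on the mixers put
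\[
\cE(w,f)=\Big\langle\sum_bw(a,b)|f(a)-f(b)|^2\Big\rangle .
\]
A {\it test function} is a complex random function with $|f|\le1$ which is stationary up to a constant factor of modulus one. It may depend on the field in an arbitrary way.

\section{The Approximate Markov Property}\label{s3}

In this section $r=r_k$ and $T=r^{-\nu/100}$. A capture of level $k<K$ takes its randomness from a few modes. The following lemma, proved in Section \ref{s6}, says that the path does not come back to them.

\begin{lemma}\label{return}
Let $k<K$. Then
\[
\E\Big[\int_{B_a}P_y(\text{the path meets a mode near $y$ before time $T$})\,dy\,;\ a\text{ is a mixer}\Big]\le Cr^\nu .
\]
The same holds for $A_a$ and the reversed process.
\end{lemma}

Let $E^-$ be an event determined by the marked path during the time $T$ before a step, and let $E^+$ be determined by the time $T$ after it. Their definitions may depend on $\cF_a$. Let $Z(E^-,E^+)$ be the rate of captures at $a$ for which both occur. Put
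\[
p^+=\E\Big[\frac1{|B|}\int_BP_y(E^+)\,dy\,\Big|\,\cF_a\Big],
\]
and define $p^-$ in the same way from $E^-$, $A$ and the reversed process.

\begin{lemma}\label{dec}
We have $\E\big[|Z(E^-,E^+)-\varphi_kp^-p^+|;\ a\text{ is a mixer}\big]\le Cr^{\nu/2}$. For $k=K$ the difference is zero, with no restriction on the time.
\end{lemma}

\noindent{\bf Proof:} The case $k=K$ follows from (\ref{prod}) and the Markov property. Let $k<K$, condition on $\cF_a$, and let $\xi$ be the vector of the remaining coefficients. A marked path can be generated by reading a coefficient only when the path meets the support of its mode. After meeting such a support, the path stays within $Cr$ of it for time $r$ with probability at least $1/2$. By the invariance of Lebesgue measure, in either direction of time,
\begin{equation}\label{hit}
\int P_x(\text{the path meets a given mode before time }T)\,dx\le CTr^2 .
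\end{equation}

We can compute $\E[Z|\cF_a]$ by running a step from $x\in A$ and, if it is a capture, running its past and its future, all three with the same $\xi$. If the three pieces use independent copies of $\xi$, the result is $\varphi_kp^-p^+$, by (\ref{prod}). The two experiments can be coupled until some piece reads a coefficient which an earlier piece has read.

We estimate the measure of this event in the second experiment. There the endpoints $x,y$ of the capture have a product law with density at most one. The modes near $x$, together with those read by the past, contain a given mode with measure at most $CTr^2$. The same is true for $y$ and the future. As there are $O(r^{-2})$ modes, these two sets intersect with measure at most $CT^2r^2$. The remaining possibilities are that the past reads a mode near $x$, or that the future reads a mode near $y$. Their measure has expectation at most $Cr^\nu$, by Lemma \ref{return}.

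The same comparison applies to $\E[Z^2|\cF_a]$, with two replicas and six pieces. Coincidences between different replicas are again bounded by (\ref{hit}). Thus the first two conditional moments of $Z$ agree with the powers of $\varphi_kp^-p^+$, up to errors of expectation $Cr^\nu$. This gives the lemma. \qed

\begin{lemma}\label{trace}
Let $k<K$. Every test function $f$ on the mixers of level $k+1$ extends to a test function $g$ on all the mixers, such that
\[
\cE(w_{k,k+1},g)\le\cE(w_{k+1},f)+\varphi_k^{3000}.
\]
\end{lemma}

\noindent{\bf Proof:} Put $w=w_{k,k+1}$, and consider the Markov chain with transition probabilities $P(a,b)=w(a,b)/w(a)$. Its invariant measure is $w(a)$. Let $g(a)$ be the expected value of $f$ at the first visit of this chain, at a time $\ge0$, to a mixer of level $k+1$ (the value is zero if there is no visit). Let $\widetilde w(c,b)$ be the rate of consecutive visits of the chain to such mixers $c$ and $b$. Since $Pg=g$ at the mixers of level $k$,
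\[
\cE(w,g)=2\operatorname{Re}\big\langle w(a)\overline{g(a)}\,(g-Pg)(a)\big\rangle=\cE(\widetilde w,f).
\]
Hence it is enough to show that $\widetilde w$ exceeds $w_{k+1}$ by little in the norm $\|F\|=\langle\sum_b|F(c,b)|\rangle$.

Let $w^{(n)}(c,b)$ be the rate of captures of level $k+1$ at $c$ which are followed by $n-1$ captures of level $k$ and then by a capture at $b$. Let $\widetilde w^{(n)}$ be the same quantity for the Markov chain. Put $n_0=\lfloor T^{1/3}\rfloor$.

Give each capture of level $k$ at $a$ two labels. The future label is the site $b$ of the next capture. The past label is $(n,c)$ if the latest capture of level $k+1$ was at $c$ and occurred $n\le n_0$ captures ago, and it is $*$ otherwise. Now replace a label by $*$ if it is not determined within time $T$, or if its site is farther than $T^2$ from $a$. The mean rate of the captures affected by this is at most $Cn_0/T$. This follows from Kac's formula for the times, and from the stationarity of $|v(X_t)|$ for the distances.

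After the replacement there are at most $Cn_0T^{12}$ pairs of labels, and Lemma \ref{dec} applies to each pair. So the joint rate of the original labels is, in mean $\ell^1$ distance, within
\[
Cn_0T^{12}r^{\nu/2}+Cn_0/T\le Cn_0/T
\]
of a product measure. It is then also within $Cn_0/T$ of the product of its own marginals, divided by its total mass. These marginals are $w^{(n)}(c,a)$ and $w(a,b)$. Summing over the mixers $a$ of level $k$, we get
\[
\sum_{n\le n_0}\Big\|w^{(n+1)}(c,b)-\sum_aw^{(n)}(c,a)P(a,b)\Big\|\le Cn_0/T .
\]
The $\widetilde w^{(n)}$ satisfy this recursion exactly, and $\widetilde w^{(1)}=w^{(1)}$. Therefore $\sum_{n\le n_0}\|w^{(n)}-\widetilde w^{(n)}\|\le Cn_0^2/T$. By Kac's formula for the chain, the excursions of length greater than $n_0$ contribute at most $C/n_0$ to $\|\widetilde w\|$. Thus
\[
\|(\widetilde w-w_{k+1})_+\|\le CT^{-1/3}\le C\varphi_k^{3333},
\]
and the lemma follows because $|f|\le1$. \qed
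\medskip

We also need lower bounds on some of the rates. We say that a mixer $a$ is {\it joined} to a mixer $b\ne a$ if
\begin{equation}\label{joined}
\int_{B_a}P_y(Y_1\in A_b)\,dy\ge\rho^\beta
\end{equation}
for all $\eps<\rho_1^2$, all choices of the levels at $a$ and $b$, and all moderate values of the coefficients at $a$ and $b$. Here $\rho$ is the smaller of the two radii. This event belongs to both $\cF_a$ and $\cF_b$.

\begin{lemma}\label{weight}
Let $w$ be $w_k$ or $w_{k,k+1}$, and let $\varphi$ be the smaller of the numbers $\varphi_l$ for the levels of the sites $a$ and $b$. Then
\[
\E\big[(\varphi^4-w(a,b))_+\,;\ a\text{ is joined to }b\big]\le\varphi_k^{3000}.
\]
For $w=w_K$ the left side is zero.
\end{lemma}

\noindent{\bf Proof:} Let $m$ be the rate of steps which start in $B_a$ and are followed at once by a capture at $b$. Such a step is not itself a capture. Apply Lemma \ref{dec} at $b$, with $E^-$ the event that the previous step starts in $B_a$. By (\ref{joined}), we get $m\ge c\varphi^2$ up to a small error. Apply it next at $a$, with $E^+$ the event that the second step after the capture is a capture at $b$. We get $w(a,b)\ge c\varphi\,\E[m|\cF_a]$, again up to a small error. The errors have expectation $O(r^{\nu/2})$, since restricting the durations of the steps to $T$ costs only $O(e^{-cT})$. For $w_K$ there are no errors. \qed

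\section{The Comparison of Consecutive Scales}\label{s4}

The following lemma is proved in Section \ref{s5}.

\begin{lemma}\label{flow}
If $\delta$ is small and then $L$ is large, there is $M$ such that the following objects exist for all small $\varphi_1$, jointly stationary with the field. There is an antisymmetric function $j(z,z')$ on pairs of neighbors in $M\Z^3$, with
\[
|j|\le C,\qquad\sum_{z'}j(z,z')=0,\qquad\E\sum_zj(0,z)\,z_1=1 .
\]
Each endpoint $z$ of an edge with $j\ne0$ has an even mixer $a_0(z)$ and an odd mixer $a_1(z)$. If $j(z,z')\neq0$, then any two of the four mixers of $z$ and $z'$ are joined to a common even mixer and to a common odd mixer. All these mixers are within distance $C$ of $z$.
\end{lemma}

Let $a$ and $a'$ be two of the four mixers $a_p(0),a_p(z)$, and let $w$ and $\varphi$ be as in Lemma \ref{weight} for their levels. That lemma and the triangle inequality give, for every test function,
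\begin{equation}\label{poinc}
\E\sum_z|j(0,z)|\,|f(a)-f(a')|^2\le C\varphi^{-4}\big(\cE(w,f)+\varphi_k^{3000}\big).
\end{equation}
For $w=w_K$ the last term is absent and $f$ need not be bounded.

The errors in Section \ref{s3} are additive, so we must work with bounded functions. We therefore replace the mean gradient of a real function by the mean gradient of a phase,
\[
J_k(f)=\E\sum_zj(0,z)\im\Big(\overline{f(a_k(0))}\,f(a_k(z))\Big),
\]
where the index of $a_k$ is taken modulo two.
\medskip

\noindent{\bf Proof of Theorem \ref{main}:} We may assume that $D=D(\eps)\le1$. Put $\theta_k=\varphi_k^{10}$. For $k=K,K-1,\dots,1$ we shall construct test functions $f_k$ on the mixers of level $k$, such that
\begin{equation}\label{ind}
\cE(w_k,f_k)\le\theta_k^2\Big(C_0D+\sum_{l=k}^K\varphi_l^5\Big),\qquad
|J_k(f_k)-\theta_k|\le\theta_k\sum_{l=k}^K\varphi_l ,
\end{equation}
where $C_0=2M^3/\mu$.

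Step 1. At level $K$ let $h(a)$ and $S(a)$ be the mean and the variance of $\psi$ on $B_a$. Start the process at a uniform point $y\in B_a$, and stop it at the end $y'$ of the next capture, which takes place at $b$. Given $y$ and $b$, the point $y'$ is uniform in $B_b$. So the mean of $(\psi(y')-\psi(y))^2$ is the mean of $(h(b)-\psi(y))^2+S(b)$.

Multiply by $\varphi_K$ and apply $\langle\cdot\rangle$. Since $\psi(X_t)$ is a local martingale, Kac's formula and (\ref{D}) bound the result by $M^3D/\mu$. The term $S(b)$ has the same average as $S(a)$, which is the mean of $(\psi(y)-h(a))^2$. Hence
\[
\cE(w_K,h)\le C_0D .
\]
The difference between $h(a_K(z))$ and the mean of $\psi$ over the period cell at $z$ is stationary and integrable. The divergence free field $j$ is orthogonal to gradients of such functions, and to their $L^2$ limits. Therefore
\[
\E\sum_zj(0,z)\big(h(a_K(z))-h(a_K(0))\big)=1 .
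\]
Put $f_K=e^{i\theta_Kh}$. The first inequality in (\ref{ind}) is clear. By (\ref{poinc}) and the bound $|\sin t-t|\le t^2$,
\[
|J_K(f_K)-\theta_K|\le C\theta_K^2\varphi_K^{-4}\le\theta_K\varphi_K .
\]

Step 2. Suppose that $f_{k+1}$ has been constructed, and let $g$ be its extension from Lemma \ref{trace}. Then $\cE(w_{k,k+1},g)+\varphi_k^{3000}\le C\theta_{k+1}^2$. Write
\[
g_z=g(a_k(z)),\qquad g'_z=g(a_{k+1}(z)),\qquad d_z=g_z-g'_z .
\]
We have $\overline{g_0}g_z-\overline{g_0'}g_z'=\overline{d_0}g_z+\overline{g_0'}d_z$. Since $j$ is stationary and divergence free,
\[
J_k(g)-J_{k+1}(g)=\E\sum_zj(0,z)\im\Big(\overline{d_0}\,(g_z-g_0)+\overline{(g_0'-g_z')}\,d_z\Big).
\]
By (\ref{poinc}),
\begin{equation}\label{swap}
|J_k(g)-J_{k+1}(f_{k+1})|\le C\varphi_{k+1}^{-4}\theta_{k+1}^2=C\varphi_{k+1}^6\theta_{k+1}.
\end{equation}

Step 3. We now raise the frequency. Let $m$ be the integer $\theta_k/\theta_{k+1}$, and let $\omega(se^{it})=se^{imt}$. This map of the unit disc is $m$-Lipschitz. For $|t|\le\pi$ we have $|\sin mt-m\sin t|\le2m^2t^2$ and $|s-s'e^{it}|^2\ge4ss't^2/\pi^2$. Thus, for any points $x,y$ of the disc,
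\[
\big|\im\big(\overline{\omega(x)}\,\omega(y)\big)-m\im(\overline xy)\big|\le5m^2|x-y|^2 .
\]
Let $f_k$ be the restriction of $\omega(g)$ to the mixers of level $k$. We use (\ref{poinc}) for two mixers of level $k$, so that $\varphi=\varphi_k$, and obtain
\[
|J_k(f_k)-mJ_k(g)|\le Cm^2\varphi_k^{-4}\theta_{k+1}^2=C\varphi_k^6\theta_k .
\]
Together with (\ref{swap}), this gives the second inequality in (\ref{ind}).

Two consecutive captures of level $k$ are also consecutive among the captures of both levels, unless a capture of level $k+1$ lies between them. The mean rate of the latter event is at most $C\varphi_{k+1}$. Hence
\[
\cE(w_k,f_k)\le m^2\cE(w_{k,k+1},g)+C\varphi_{k+1}
\le m^2\cE(w_{k+1},f_{k+1})+\theta_k^2\big(\varphi_k^{1000}+C\varphi_k^{80}\big).
\]
This gives the first inequality in (\ref{ind}).

Step 4. For $k=1$, the inequalities (\ref{ind}) and (\ref{poinc}) imply
\[
\theta_1^2/4\le J_1(f_1)^2\le C\varphi_1^{-4}\theta_1^2\,(C_0D+3\varphi_1^5).
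\]
If $\varphi_1$ is small, it follows that $D(\eps)\ge c\varphi_1^4$ for all $\eps<\rho_1^2$. Larger values of $\eps$ are covered by (\ref{D}). \qed

\section{The Percolation of the Mixers}\label{s5}

Call a site $a$ {\it hyperbolic} if $\|v(a+\cdot)-v_*\|_{C^1(\cN)}<\kappa$. Its {\it principal leaf} is the unstable leaf with the word $111\dots$. For distinct hyperbolic sites we write $a\to b$ if the flow of $v$ carries an arc of the principal leaf of $a$ onto a curve which crosses the square $[-1,1]^2\subset b+\Sigma^-$ from $x_1=-1$ to $x_1=1$. The time of the motion is required to be continuous along the arc. The two lemmas of this section are proved in Section \ref{s6}.

\begin{lemma}\label{link}
Let $a\to b$, and let the coefficients at $a$ and $b$ be moderate. Then $a$ is joined to $b$, provided that $\varphi_1$ is below a positive threshold. The threshold depends only on $v$ near the two sites and the connecting orbits.
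\end{lemma}

Fix a small $c_0>0$. We condition on $U$, and work in a region where $U(\cdot/L)$ is within $\delta^3$ in $C^1$ of a constant vector $V$, with $c_0\le|V|\le1/c_0$. Let $t$ be the coordinate along $V$, called the height, and let $y\in\R^2$ be the transversal coordinate. Let $\cG_t$ be generated by the noise $\mathcal W$ below the height $t+5$. The {\it truncated flow} is obtained by replacing $u$ with $u\min(1,\delta^{-0.9}/|u|)$. Its orbits are graphs over $t$.

A set in a horizontal plane {\it occupies} a point $y$ if it contains an arc of diameter at least $R$ in the disc of radius $2R$ about $y$. Put $H=R^2/\delta^2$.

\begin{lemma}\label{spread}
For each $\eta>0$ there is $R\ge10$ such that the following holds for all small $\delta$. Let $\Gamma$ be a $\cG_t$-measurable arc which occupies $y$ at height $t$, and let $H\le t'-t\le2H$. Then there is an event of conditional probability at least $1-\eta$ on which the image of $\Gamma$ at height $t'$, under the truncated flow, occupies every point within $10R$ of $y$. Given $\cG_t$, this event depends only on the noise below the height $t'+1$ and within transversal distance $100R$ of $y$.
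\end{lemma}

We shall force local patterns by shifting the noise. By (\ref{q}), $1/\widehat q$ and its derivatives grow polynomially. So every smooth divergence free field $h$ with compact support equals $\curl(q*g)$ for a Schwartz function $g$. Cutting $g$ off at distance $d$ from the support of $h$ changes $h$ by $O(d^{-10})$ in $C^1$. For large $d$ this has a negligible effect on orbits of length $O(d)$ in the constant flow outside that support.
\medskip

\noindent{\bf Proof of Lemma \ref{flow}:} Step 1. Consider a vertical cylinder of radius $\delta^{-1.2}$ and of height between $H$ and $2H$. Let $m_i$ be the maximum of $|u|+|\nabla u|$ over its $i$-th slab of unit height. The cylinder is {\it calm} if
\[
\max m_i\le\delta^{-0.9},\qquad\sum m_i\le\delta^{-2.1}.
\]
By Gaussian concentration this fails with probability at most $\exp(-\delta^{-1.7})$. In a calm cylinder the orbits which start within $2R$ of the axis move sideways by $O(\delta^{-1.1})$, so they stay inside and coincide with the truncated orbits.

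Below, $\eta$ is a small absolute constant, $R$ is given by Lemma \ref{spread}, and $\delta$ is small. After $\delta$ is fixed we choose large numbers $s,n,n',M,L$, in this order.

Step 2. We define $a_0(z)$ and $a_1(z)$, using $V=U(z/L)$ and measuring the height from $z$. By the two facts at the beginning of Section \ref{s2}, there is a compactly supported $h$ with the following properties. The field $V+h$ equals $v_*$ at a site of a prescribed parity. Its flow carries an arc of the principal leaf to a curve which is $1$-dense in a horizontal disc of radius $2sR$.

Place this pattern in the middle of a very large cube $Q$, of side greater than $10(\delta^{-1.2}+sR)$, whose top face is at height $2$. Consider the part of $\delta u$ generated by the noise in $Q$. We say that $Q$ succeeds if this part is sufficiently close to $h$ in $C^1(\R^3)$. Then the site is hyperbolic, the image of the leaf at height $0$ is $2$-dense in such a disc, and the noise in $Q$ contributes at most $1$ to $|u|+|\nabla u|$ above the height $-1$. The probability of success is positive, by the Cameron--Martin theorem and the positivity of Gaussian small balls. By compactness it is bounded below uniformly in $V$ and in the position of $Q$.

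Take $n$ disjoint cubes for each parity, at a bounded distance from $z$. Let $a_p(z)$ be the site in the first successful cube of parity $p$. Both sites exist with probability close to one if $n$ is large.

Step 3. Let $z'$ be a neighbor of $z$, and let $a$ be one of the four sites of $z$ and $z'$. We use the coordinates of $z$. For large $L$ the direction of $U(z'/L)$ is as close to that of $V$ as we like. So the curve coming from $a$ is $3$-dense in a horizontal disc of radius $2sR-1$ at the height $t_0$ of $z$ or $z'$, and the choice of $a$ is $\cG_{t_0}$-measurable. We condition on the noise in the cubes used to choose $a$.

Divide the heights from $t_0$ to $5MH$ into layers, numbered from zero, by the planes $t\in H\Z$ with $t\ge t_0+H$. Choose points $y_l\in\R^2$ with $|y_{l+1}-y_l|\le R$, which start at the center of the disc and lie on the axis through $z$ for $l\ge3M$. Fix a horizontal unit vector $e$. The {\it node} $(l,i)$, $i\ge1$, is the point $y_l+iRe$ at the bottom of the layer $l$. The nodes $(0,i)$ with $i\le s$ are occupied by the image of the leaf of $a$, and we keep one arc at each of them.

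A node is {\it closed} if the cylinder above it is not calm, or if it has an arc for which the event of Lemma \ref{spread} fails. An open node with an arc passes arcs to the nodes $(l+1,i')$ with $|i'-i|\le1$. Each node keeps one of the arcs it receives. The nodes with $l=0$, $i>s$, and those with $i>M$, are formally declared open and are not used.

For every finite set $S$ of nodes,
\begin{equation}\label{peierls}
\Pb(\text{all the nodes of $S$ are closed})\le\eta_1^{|S|},
\end{equation}
where $\eta_1$ is as small as we wish if $\eta$ and $\delta$ are small. Indeed, at least half of the nodes must be closed for the same reason. The failures in Lemma \ref{spread} have a bounded range of dependence within a layer, given the past. Each cylinder is independent of all but $C\delta^{-1.2}$ others, which is negligible against the bound of Step 1. That bound also holds in the layer $0$, because the successful cube contributes at most $1$ there.

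As in \cite{DD}, call a node reachable if it is the end of a path which starts at some $(l',0)$ and makes moves of two kinds: from $(l,i)$ to a closed node $(l,i+1)$, and from $(l,i)$ to $(l\pm1,i-1)$. Let $i(l)-1$ be the largest $i\ge0$ for which $(l,i)$ is reachable. Then $(l,i(l))$ is open and $|i(l+1)-i(l)|\le1$.

A self-avoiding path of $m$ moves which ends at a node contains more than $m/2$ closed nodes. By (\ref{peierls}), the expected number of such paths ending in a given layer is at most $m(3\sqrt{\eta_1})^m$. Hence $i(0)\le s$ and $\max i(l)\le M$, with probability close to one if $s$ and $M$ are large. In this case all the nodes $(l,i(l))$ receive arcs.

Select $n'$ of the planes between the heights $4MH$ and $5MH$, at least $M/2n'$ layers apart. With probability tending to one as $M\to\infty$, all the self-avoiding paths ending on these planes have fewer than $M/4n'$ moves. Such paths are disjoint for different planes. So the probability that they exist for $m$ given planes is at most $(C\sqrt{\eta_1})^m$, with an absolute $C$. Consequently $i(l)=1$ on at least three quarters of the selected planes, with probability close to one if $n'$ and $M$ are large.

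Apply this to two of the four sites, $a$ and $a'$. For a selected plane at height $t$, let $E_t$ be the event that the point $Re$ in it receives arcs from both $a$ and $a'$, and that the cylinder above it is calm. We have shown that, with probability close to one, at least $n'/2$ of the events $E_t$ occur.

Step 4. Suppose that both arcs are present at height $t$. Each of them crosses a small square annulus, and we can take the two annuli disjoint. Hence there are two disjoint rectangles of a fixed small size, each of which is crossed from one long side to the other by one of the arcs.

There is a compactly supported $h$, located above this plane, with the following properties. The field $V+h$ equals $v_*$ at a site $b$ of a prescribed parity. Its flow carries neighborhoods of the two rectangles to two disjoint strips across $b+\Sigma^-$, so that the images of the arcs cross $[-1,1]^2$ with a margin. By compactness, finitely many patterns $h$, up to translations, suffice for all $V$ and all positions of the rectangles. They work for all sufficiently small $C^1$ perturbations. We place them high enough for the cut off function $g$ to be supported above the height $t+5$. None of this depends on $\delta$.

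In a calm cylinder $\delta u$ has $C^1$ norm at most $\delta^{0.1}$. So, for small $\delta$, the shift of the noise by $g/\delta$ maps $E_t$ into the event $F_t$ that $a\to b$ and $a'\to b$ for a site $b$ of the prescribed parity in this layer. The choice of $g$ is $\cG_t$-measurable. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[
\Pb(F_t|\cG_t)\ge c\,\Pb(E_t|\cG_t)^2 ,
\]
where $c$ does not depend on $s,n,n',M$. Both events are determined before the next selected plane. By the martingale law of large numbers, $\sum\Pb(E_t|\cG_t)\ge n'/4$ with probability close to one, and then $\sum\Pb(F_t|\cG_t)\ge cn'/16$. The probability that this holds while no $F_t$ occurs is at most $e^{-cn'/16}$.

Step 5. Call the edge $zz'$ open if its four sites exist, and any two of them are connected by $\to$ to a common site of each parity, by orbits which stay within $C_1M$ of $z$. Here $C_1$ depends on $\delta$, but not on $s,n,n',M$. Given $U$, the edges have range of dependence $O(C_1M)$. We have proved that an edge is open with probability as close to one as we like, provided that $c_0\le|U(\cdot/L)|\le1/c_0$ near it and that $U(\cdot/L)$ varies sufficiently little there. We choose $s,n,n',M$ so that Peierls' argument applies.

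Divide the plane $x_3=0$ into squares of side $M\lfloor L/M\rfloor$. A square is {\it good} if it is surrounded by an open circuit in the interior of the annulus formed by its eight neighbors. Almost surely $U$ has no zeros on a given plane, since it is smooth and its three components have a bounded joint density. So a square is good with probability close to one if $c_0$ was chosen small and $L$ is large.

We require in addition that, for the edges of the circuit, $\varphi_1$ be below the thresholds of Lemma \ref{link}, and that all the coefficients within $C_1M$ of the annulus be moderate. For small $\varphi_1$ this changes the probability as little as we like. (The pair $\mathcal W_0,\mathcal W$ and the decomposition of Section \ref{s2} are taken conditionally independent given $v$.) The failures caused by the coefficients have a bounded range of dependence, measured in squares, and so do all the other failures. Hence the bad squares satisfy a bound of the form (\ref{peierls}).

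By Peierls' argument and Menger's theorem, a block of $m\times m$ squares is crossed in the direction $e_1$ by $m/2$ disjoint chains of good squares, with probability tending to one. The circuits around adjacent squares intersect, so each chain gives a simple open path. Send a unit current along each of these paths. The sum is a bounded flow on the open edges. It is divergence free away from the boundary of the block, and its total current in the direction $e_1$ is at least $cm^2$.

Average this flow over all the positions of the block in the planes parallel to $x_3=0$, and take a weak-$*$ limit in $L^\infty$ as $m\to\infty$. The limit is a bounded, stationary, divergence free flow, whose mean first component is bounded below independently of $\varphi_1$. After normalization it is the required $j$, by Lemma \ref{link}. \qed

\section{Proof of the Technical Lemmas}\label{s6}

\noindent{\bf Proof of Lemma \ref{doeblin}:} Fix $x\in A$ and $y\in B$. We shall bound the density on the $\rho$-neighborhood of $y$ in $B$. Let $n$ be the least integer with $(\lambda/2)^{-n}\le\rho$. There is an orbit $z(t)$ of $v'$ which follows the first $n$ letters of the stable leaf of $x$ and then the last $n$ letters of the unstable leaf of $y$, and which passes within $C\rho$ of both $x$ and $y$. Let $t_0<\dots<t_{2n+2}$ be the times at which it crosses the sections.

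We first describe the random displacements. Suppose that the process is within $R_1\rho$ of $z(t)$, where $z(t)$ is either close to $x$ or close to $\Sigma^+$. For $k<K$, let $\xi\in\R^3$ consist of the coefficients of the three modes whose center is nearest to the orbit in this cube. For $k=K$, let $\xi$ be the increment of $W$ over the next unit of time, and write $W$ on this interval as a linear function plus an independent bridge.

With probability at least $c$, the remaining Brownian noise, and the boundedly many other coefficients of level $k<K$ met by the path, are bounded by a constant. On this event the position after a time $s\in[1.8,2.7]$ is
\begin{equation}\label{kick}
z(t+s)+\rho\big(\xi+e_s(\xi)\big),\qquad|e_s(0)|\le C(1+R_1),\quad\operatorname{Lip}e_s\le1/10 ,
\end{equation}
for $\xi$ in any fixed ball, if $\rho$ is small. This follows from the equation in variations. Indeed, the field in the cube is within $5\kappa$ of $e_3$ in $C^1$, and for $k<K$ we have $\sqrt\eps\le\rho\ll r_k$ and $\int w_i\,dx_3=e_i$.

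Choose $\mu$ so small that the clock does not ring during $[t_i,t_{i+1}]$ with probability at least $1/2$. Choose $C_2$ so large that $W$ oscillates by at most $C_2$ on this interval with probability at least $1/2$. Fix noise of this kind on all the intervals. This has probability at least $4^{-2n-2}$.

Near a section, let $\pi$ be the projection onto it along $v'$, and let $\tau$ be the time of flight from it. Consider the boxes
\[
\Pi_i=\big\{|\pi-z(t_i)|_\infty\le R_0\rho,\ \ |\tau|\le C(i+1)R_0\rho\big\}.
\]
The stochastic flow from $t_i$ to $t_{i+1}$ acts on $\pi$ as the Poincar\'e map, up to an error $O(C_2\rho)$, and it changes $\tau$ by $O(R_0\rho)$. Let $R_0$ be a large constant. Then the image of a curve which crosses $\Pi_i$ in the direction $x_1$ contains a curve which crosses $\Pi_{i+1}$ in this direction. Moreover, the stochastic flow is $2\lambda$-Lipschitz near $z(t_i)$, in a norm which gives a small weight to $x_3$.

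By (\ref{kick}) in the inlet, for $|\xi_2|,|\xi_3|\le1$ the segment $|\xi_1|\le2R_0$ is mapped to a curve which contains a crossing of $\Pi_0$. So for some value of $\xi_1$ the path visits all the boxes. For $\xi_1$ within $(2\lambda)^{-2n-2}$ of this value, it stays within $C\rho$ of that path. Thus, with probability at least $c(8\lambda)^{-2n}$, the process arrives near $\Sigma^+$, within $C\rho$ of the orbit $z$, before the clock rings.

Now use (\ref{kick}) in the outlet. For the times $s$ in an interval of length $\rho$, the position has density at least $c\rho^{-3}$ on the $\rho$-neighborhood of $y$. The clock first rings in this interval with probability at least $c\rho$. All these steps are regular. So the density in question is at least
\[
c(8\lambda)^{-2n}\rho^{-2}\ge c\,16^{-2n}\ge\rho^\beta ,
\]
if $N$ is large and $\rho$ is small. \qed
\bigskip

\noindent{\bf Proof of Lemma \ref{return}:} By symmetry it is enough to consider $B_a$. In this proof $r$ denotes a large constant multiple of $r_k$. We estimate the mean rate of an event which depends only on $v$ and the two-sided path, and which includes the condition that $v$ is within $3\kappa$ of $v_*$ at $a$.

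Let $n$ be the largest integer with $(2\lambda)^n\le r^{-1+\nu}$. For large $N$ we have $(\lambda/2)^n\ge r^{-1+2\nu}$. A {\it run} is an orbit segment $p_0,\dots,p_n$ of the return map of $v$ on $\Sigma$, along the branches $1,\dots,N$. Its size is $\max|p_i|_\infty$. If $p$ starts (or ends) a run of size $m\le3/2$, then every point within $Cr$ of $p$ starts (or ends) a run of size at most $m+Cr^\nu$.

We may assume that $W$ oscillates by less than $1/r$ on each unit interval in $[-2T,2T]$. Since $\sqrt\eps<r^{100}$, the path then follows the stream lines within $r^{90}$ for the duration of a run. Number the passages of the path through the core which cross $\Sigma$ in $[-2,2]^2$, and let $p_i$ be the crossing points. There are $O(T)$ passages. Call $i<j$ a {\it close pair} if $|p_i-p_j|\le100r$. Call the pair {\it deep} if, in addition, $p_j$ ends a run or $p_i$ starts one.

Suppose that the path from $y\in B_a$ meets a mode near $y$. Follow both visits to the outlet back to the core. We obtain a close pair. The stream line through $y$ passes within $Cr^{99}$ of an unstable leaf, so both points of the pair end runs of size at most $1$. Thus it is enough to estimate the rate of deep pairs of this size.

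Step 1. If a deep pair has $j-i\le n$, then $p_i$ returns to within $Cr$ of itself along a word of length $m\le n$. For a given word, such points form a set of length $O(r(\lambda/2)^{-m})$ on each line $x_2=\rm const$. Since $N<\lambda/2$, their total area is $O(r)$. So these pairs have rate $O(Tr)$, and we exclude them.

Step 2. For any other deep pair, put $l=j-n$ if $p_j$ ends a run, and $l=i+n$ otherwise. Then $i<l<j$. Suppose that $l$ forms a close pair with another passage $l'\in[i,j]$. Either both $p_l$ and $p_{l'}$ start runs, or both end runs. So this is again a deep pair, and it is shorter than the original one.

We repeat this as long as possible. There are $O(T)$ repetitions, and $Tr^\nu$ is small, so the sizes of the runs stay below $3/2$. We arrive at a deep pair for which $l$ is close to no other passage in $[i,j]$. The two cases in the definition of $l$ are interchanged by reversing time and replacing $w_1$ with $w_2$. We therefore treat only the case $l=j-n$.

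Step 3. There are times $t'<t$ in $\frac1{10}\Z$, belonging to the passages $i$ and $l$, at which $-\frac52\le x_3\le-2$. Fix them, at the cost of a factor $CT^2$. By the invariance of Lebesgue measure we may start the process at time $t'$ from a uniform point of the core.

Apply (\ref{CM}) with the exponent $\sigma-\frac12>\alpha$ to obtain a new decomposition
\[
v=\bar v+\sum_x\xi_x\,r^{\sigma-1/2}w_1\Big(\frac{\cdot-x}r\Big),
\]
where $x$ runs through the points of $r\Z^3$ in the part $[-2,2]^2\times[-1,1]$ of the core. Since $\sigma>3/2$, we can fix $\nu'\in(0,\sigma-\frac32)$. We may assume that all $|\xi_x|\le r^{-\nu'}$. Then the sum is $o(1)$ in $C^1$, and it moves the stream lines in the core by $o(r)$.

On each horizontal plane of this grid take the point nearest to the stream line of $\bar v$ through $X_t$. Let $I$ be the set of these points. Then $|I|\asymp1/r$. Put
\[
h=|I|^{-1/2}\sum_{x\in I}r^{\sigma-1/2}w_1\Big(\frac{\cdot-x}r\Big),\qquad
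\xi_*=|I|^{-1/2}\sum_{x\in I}\xi_x,\qquad\widetilde v=v-\xi_*h .
\]
By the choice of $l$, the path does not meet the support of $h$ during $[t',t]$. On this event $\xi_*$ is a standard Gaussian variable, given $\bar v$, $\widetilde v$ and the path on $[t',t]$. We may assume that $|\xi_*|\le r^{-\nu'}$.

Follow $\widetilde v+\xi_*h$ from $X_t$ to the height $x_3=2$, and then go back to $\Sigma$ along $\widetilde v$. Call the resulting point $p(\xi_*)$. Near the stream line $h$ is a nonnegative multiple of $e_1$, and its integral along the stream line is of order $|I|^{1/2}r^{\sigma+1/2}\asymp r^\sigma$. By the equation in variations, $dp/d\xi_*$ lies in the expanding cone and has length of order $r^\sigma$.

Again by the choice of $l$, the next $n$ passages avoid the support of $h$. So $p_j$ is, up to $O(r)$, the image of $p(\xi_*)$ under $n$ returns of $\widetilde v$. The curve $p(\cdot)$ is much shorter than $(2\lambda)^{-n}$, and therefore follows a single word. Its image is traversed, monotonically in $x_1$, with speed at least
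\[
cr^\sigma(\lambda/2)^n\ge cr^{\sigma-1+2\nu}=cr^{1-2\nu}.
\]
The point $p_i$ is determined by the path on $[t',t]$. Hence the condition $|p_j-p_i|\le100r$ confines $\xi_*$ to an interval of length $Cr^{2\nu}$.

Altogether, the mean rate is at most $CT^2r^{2\nu}+CTr\le Cr^\nu$. \qed
\bigskip

\noindent{\bf Proof of Lemma \ref{link}:} Moderate coefficients at $a$ and $b$ change the field by $O(r_1^{97})$ in $C^1$. So both sites are mixers, and all the fields in question are as close to $v$ as we like.

Let each of the two fields $v'$ carry its leaves to the sections $x_3=9/4$ of the outlet of $a$ and $x_3=-9/4$ of the inlet of $b$. The unstable leaves whose words begin with sufficiently many letters $1$ are close to the principal leaf. Therefore each of them has an arc whose image crosses the inlet of $b$ and meets every stable leaf.

By (\ref{thick}) we obtain $c\rho^{-2+\beta/2}$ connecting orbits, any two of which are $c\rho$ apart at one of their ends. The transit map is bi-Lipschitz, so they are $c\rho$ apart in the outlet. Here $c$ depends on the connection. Tubes of radius $c\rho$ around these orbits fill a volume at least $c\rho^{\beta/2}$ in $B_a$. Since $\sqrt\eps\le\rho$, a path from such a tube stays within $\rho/2$ of its orbit, and ends its first step in $A_b$, with probability at least $c$. This gives (\ref{joined}) for small $\rho$, and $\rho\le\rho_1$. \qed
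\bigskip

\noindent{\bf Proof of Lemma \ref{spread}:} Choose $m$ points of $\Gamma$, within $2R$ of $y$, at mutual distance at least $R/m$. We first find the limit of their motion as $\delta\to0$. This is the limit of \cite{KP}; we include the argument because $u$ is only $C^1$.

Up to an error $O(\delta^3(1+|u|)^5)$, a truncated orbit satisfies
\[
\frac{dy}{dt}=\frac{\delta}{|V|}u_\perp-\frac{\delta^2}{|V|^2}u_\parallel u_\perp ,
\]
and its slope is $O(\delta^{0.1})$. Let $y_t\in\R^{2m}$ be the vector of the $m$ positions. For a smooth compactly supported $f$ put $G(y,t)=\sum_iu_\perp(y^i,t)\cdot\nabla_if(y)$. Then $\E[G(y_{t-6},t)|\cG_{t-6}]=0$. By the continuity of $\nabla u$,
\[
G(y_t,t)-G(y_{t-6},t)=\frac\delta{|V|}\int_{t-6}^t\sum_iu_\perp(y^i_{t-12},s)\cdot\nabla_iG(y_{t-12},t)\,ds+o(\delta)
\]
in every $L^p$. The field in this formula is independent of $\cG_{t-12}$. The first twelve units of height move the points by $o(1)$, so all the estimates are uniform in the conditioning.

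The same splitting for linear $f$ gives tightness on the time scale $\delta^{-2}$, by Burkholder's inequality. The formula shows that every limit solves a martingale problem with a constant drift for each point. This drift is invariant under rotations about $V$, and so vanishes. The covariation of the points $i$ and $j$ has density
\[
|V|^{-2}\int_{-\infty}^\infty\E\,u_\perp(y^i,0)\otimes u_\perp(y^j,s)\,ds .
\]
For $i=j$ it is a positive multiple of the identity, by isotropy and (\ref{q}). It is zero if $|y^i-y^j|\ge1$. Thus the limiting points are independent planar Brownian motions until two of them come within distance $1$.

Planar Brownian motion does not hit points. So, for fixed $m$, the probability of such an encounter before the time $2R^2$ tends to zero as $R\to\infty$. Cover the disc of radius $20R$ about $y$ by boundedly many discs of radius $R/2$. Each Brownian motion stays within $50R$ of $y$, and ends in a given small disc, with probability at least $c=c(c_0)$. Take $m$ large, then $R$ large, and then $\delta$ small. With probability at least $1-\eta$, each small disc receives a point whose orbit stays within $50R$ of $y$. This is the required event.

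On this event the image of $\Gamma$ is an arc which passes within $R$ of any given $y'$ with $|y'-y|\le10R$, and which also leaves the disc of radius $2R$ about $y'$. Hence it occupies $y'$. \qed

\begin{thebibliography}{99}

\bibitem{ABK} S. Armstrong, A. Bou-Rabee, T. Kuusi, Superdiffusion and anomalous regularization in self-similar random incompressible flows, arXiv:2601.22142.

\bibitem{AV} S. Armstrong, V. Vicol, Anomalous diffusion by fractal homogenization, Ann. PDE 11 (2025).

\bibitem{AM} M. Avellaneda, A. Majda, An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows, Comm. Math. Phys. 138 (1991).

\bibitem{CX} R. Carmona, L. Xu, Homogenization for time-dependent two-dimensional incompressible Gaussian flows, Ann. Appl. Probab. 7 (1997).

\bibitem{CIN} W. Cooperman, G. Iyer, J. Nolen, Residual diffusivity for expanding Bernoulli maps, arXiv:2505.19378.

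\bibitem{CSS} M. Cranston, M. Scheutzow, D. Steinsaltz, Linear expansion of isotropic Brownian flows, Electron. Comm. Probab. 4 (1999).

\bibitem{DD} N. Dirr, P. Dondl, G. Grimmett, A. Holroyd, M. Scheutzow, Lipschitz percolation, Electron. Comm. Probab. 15 (2010).

\bibitem{DKK} D. Dolgopyat, V. Kaloshin, L. Koralov, A limit shape theorem for periodic stochastic dispersion, Comm. Pure Appl. Math. 57 (2004).

\bibitem{Du} P. Duarte, Plenty of elliptic islands for the standard family of area preserving maps, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 11 (1994).

\bibitem{FK1} A. Fannjiang, T. Komorowski, A martingale approach to homogenization of unbounded random flows, Ann. Probab. 25 (1997).

\bibitem{FK2} A. Fannjiang, T. Komorowski, Turbulent diffusion in Markovian flows, Ann. Appl. Probab. 9 (1999).

\bibitem{FP} A. Fannjiang, G. Papanicolaou, Convection enhanced diffusion for periodic flows, SIAM J. Appl. Math. 54 (1994).

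\bibitem{Is} M. Isichenko, Percolation, statistical topography, and transport in random media, Rev. Modern Phys. 64 (1992).

\bibitem{IN} G. Iyer, J. Nolen, Residual diffusivity for noisy Bernoulli maps, arXiv:2409.12410.

\bibitem{KH} V. Kaloshin, B. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, Ann. of Math. 165 (2007).

\bibitem{KP} H. Kesten, G. Papanicolaou, A limit theorem for turbulent diffusion, Comm. Math. Phys. 65 (1979).

\bibitem{KLO} T. Komorowski, C. Landim, S. Olla, Fluctuations in Markov Processes, Springer, 2012.

\bibitem{K} L. Koralov, Random perturbations of 2-dimensional Hamiltonian flows, Probab. Theory Related Fields 129 (2004); arXiv:0903.0436.

\bibitem{K2} L. Koralov, Transport by time dependent stationary random flows, Comm. Math. Phys. 199 (1999).

\bibitem{Kr} R. Kraichnan, Diffusion by a random velocity field, Phys. Fluids 13 (1970).

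\bibitem{Nu} E. Nummelin, A splitting technique for Harris recurrent Markov chains, Z. Wahrsch. Verw. Gebiete 43 (1978).

\bibitem{Oe} K. Oelschl\"ager, Homogenization of a diffusion process in a divergence-free random field, Ann. Probab. 16 (1988).

\bibitem{PC} R. Phythian, W. Curtis, The effective long-time diffusivity for a passive scalar in a Gaussian model fluid flow, J. Fluid Mech. 89 (1978).

\bibitem{Ta} G. I. Taylor, Diffusion by continuous movements, Proc. London Math. Soc. 20 (1922).

\end{thebibliography}

\end{document}
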